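\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\begin{document}

\title{Decay of correlations at criticality:\\
the anomalous dimension of the $\Phi^4$ field\\
and of the Ising model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-point functions of the critical Ising and $\phi^4$ models on $\Z^3$ are $O(|x|^{-1-\eta_0})$ for a universal $\eta_0>0$. The estimate is uniform in the lattice spacing, so it also holds for the Euclidean $\Phi^4_3$ field up to its critical point. Hence the anomalous dimension is positive, and the large scale behaviour is not that of the free field. The first part of the proof is a lower bound on the connected four-point function of any Ising ferromagnet, obtained from random currents. The second part uses reflection positivity to show that this bound is incompatible with free field decay. The four-point bound also gives hyperscaling up to a logarithm along a sequence of scales.
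\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 81T08, 82B20, 82B27, 60K35

\noindent\textbf{Keywords:} decay of correlations, anomalous dimension, $\Phi^4_3$ model, Ising model, random currents, reflection positivity

\tableofcontents

\section{Introduction}

Stochastic quantization has recently produced new proofs of decay of correlations for Euclidean quantum fields. Gubinelli, Hofmanov\'a and Rana~\cite{GHR} treated the exponential interaction in two dimensions, and proposed the non-convex $\Phi^4_2$ and $\Phi^4_3$ models as the next test. The high temperature regime of these models has since been analysed along such lines in~\cite{BDW,DHYZ,DG}. See also~\cite{FO,BFS} for the classical results at weak coupling, \cite{GH} for a construction at all couplings, and \cite{BD} for log-Sobolev inequalities. All these decay estimates concern massive theories.

This paper is about the end point of the high temperature phase of $\Phi^4_3$, where the mass vanishes~\cite{MR}. Since the work of Wilson and Fisher~\cite{WF}, correlations at this point are expected to decay like $|x|^{-1-\eta}$ with an \emph{anomalous dimension} $\eta>0$, whereas the free field has $\eta=0$. The same exponent should govern the critical Ising model on $\Z^3$, and the numerical conformal bootstrap gives $\eta\approx0.0363$~\cite{KPSV}.

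Much less is known rigorously. The infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS} gives $\eta\ge0$, and Duminil-Copin and Panis~\cite{DCP} proved that $\eta\le1/2$ if the exponent exists. The Ising transition is continuous~\cite{ADS}, with a polynomial one-arm bound~\cite{OA}. In dimensions $d\ge4$ the scaling limits are Gaussian~\cite{A,F,ADC}. Non-Gaussian fixed points have been constructed for long-range models with a small parameter~\cite{BMS,Sl}. For the nearest neighbour models in three dimensions, to our knowledge, it was not even known that the critical two-point function is $o(|x|^{-1})$.

We consider on $\Z^3$ the infinite volume limit $\langle\cdot\rangle$, with free boundary conditions, of the measures proportional to
\begin{equation}\label{model}
\exp\Big(\sum_{\{x,y\}:\,x\sim y}\phi_x\phi_y\Big)\prod_x\rho(\dd\phi_x).
\end{equation}
For the $\phi^4$ model, $\rho(\dd t)=\exp(-\frac\lambda4t^4-\frac r2t^2)\,\dd t$ with $\lambda\in(0,\infty)$ and $r\in\R$. For the Ising model at inverse temperature $\beta$, $\rho=\delta_{\sqrt\beta}+\delta_{-\sqrt\beta}$, so that $\phi=\sqrt\beta\,\sigma$, and we set $\lambda:=\infty$. Write $G(x-y)=G_{xy}:=\langle\phi_x\phi_y\rangle$ and
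\[
U_4(x,y,z,t):=\langle\phi_x\phi_y\phi_z\phi_t\rangle-G_{xy}G_{zt}-G_{xz}G_{yt}-G_{xt}G_{yz}.
\]
A model is \emph{subcritical} if $\sum_xG(x)<\infty$. This happens for $r>r_c(\lambda)$, respectively $\beta<\beta_c$, and the model at the threshold is \emph{critical}. By~\cite{ABF} this is the usual critical point. Our main result is the following.

\begin{theorem}\label{thm-main}
There are universal constants $\eta_0>0$ and $C<\infty$ such that every subcritical or critical model \eqref{model} satisfies
\begin{equation}\label{main}
G(x)\le\frac{C}{|x|}\,\big(1+\min(1,\lambda)\,|x|\big)^{-\eta_0},\qquad x\in\Z^3\setminus\{0\}.
\end{equation}
In particular, the Ising model on $\Z^3$ satisfies $\langle\sigma_0\sigma_x\rangle_{\beta_c}\le C\beta_c^{-1}|x|^{-1-\eta_0}$.
\end{theorem}

The dependence on $\lambda$ in \eqref{main} is the one needed for the continuum limit. Fix $\bar\lambda>0$ and take $\lambda=\bar\lambda\varepsilon$ and $r=6+\varepsilon^2m_\varepsilon^2$. Then $\varphi_\varepsilon(x):=\varepsilon^{-1/2}\phi_{x/\varepsilon}$ is the usual approximation on $\varepsilon\Z^3$ of the $\Phi^4_3$ field with coupling $\bar\lambda$ and bare squared mass $m_\varepsilon^2\in\R$.

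\begin{corollary}\label{cor}
Let $\varphi$ be a limit in law in $\mathcal S'(\R^3)$ of fields $\varphi_\varepsilon$, $\varepsilon\to0$, built from subcritical or critical models. Let $F_1,F_2:\R\to\R$ be bounded and $1$-Lipschitz, and let $f$ be smooth and supported in the unit ball. Then, for $|x_1-x_2|\ge4$,
\[
\big|\mathrm{Cov}\big(F_1(\varphi(f(\cdot-x_1))),\,F_2(\varphi(f(\cdot-x_2)))\big)\big|
\le\frac{C\,\|f\|_{L^1}^2}{|x_1-x_2|\,(1+\bar\lambda|x_1-x_2|)^{\eta_0}}.
\]
\end{corollary}

This bound survives further limits in law. It therefore covers the critical $\Phi^4_3$ theory also when that theory is approached from the high temperature phase of the continuum model.

The proof combines two arguments.
\begin{description}
\item[Random currents.] If $G$ decays more slowly than $|x|^{-3/2}$ by a power, then $|U_4|$ is comparable to $G^2$. The key step adapts an exchange argument of Lyons, Peres and Schramm~\cite{LPS} for loop-erased random walks.
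\item[Reflection positivity.] If the infrared bound is saturated, with a constant prefactor, over many consecutive scales, then $G$ is almost harmonic there. This forces $|U_4|$ to be much smaller than $G^2$. It is a Euclidean counterpart of the Jost--Schroer--Pohlmeyer theorem~\cite{P}, and we prove it without assuming rotation invariance.
\end{description}

The first argument gives a correlation inequality of independent interest. For four points $x_1,\dots,x_4$ and a finite non-empty set $A$ of sites, put
\begin{align*}
T_A&:=\sum_{u\in A}\ \prod_{i=1}^4G_{x_iu},\\
Q_A&:=\sum_{u,v\in A}\Big(\frac{\mathbf 1_{u=v}}{3\lambda}+G_{uv}^2\Big)\sum_{\substack{I\subset\{1,2,3,4\}\\|I|=2}}\ \prod_{i\in I}G_{x_iu}\prod_{i\notin I}G_{x_iv}.
\end{align*}

\begin{theorem}\label{thm-U4}
Every ferromagnetic Ising or $\phi^4$ model without external field on a finite connected graph satisfies
\begin{equation}\label{U4lower}
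-U_4(x_1,x_2,x_3,x_4)\ge\frac{T_A^2}{4\,Q_A}.
\end{equation}
The same holds for the infinite volume models \eqref{model}.
\end{theorem}

\begin{remark}
Aizenman's tree diagram bound~\cite{A} estimates $|U_4|$ from above by a multiple of $T_{\Z^3}$. Inequality \eqref{U4lower} reverses it at the cost of one bubble diagram $B:=\frac1{3\lambda}+\sum_xG(x)^2$. Indeed, in a subcritical model with susceptibility $\chi:=\sum_xG(x)$, letting $A\uparrow\Z^3$ and using the Cauchy--Schwarz inequality gives
\[
\sum_{x,y,z}|U_4(0,x,y,z)|\ge\frac{\chi^4}{24B}.
\]
The earlier lower bounds that we know of either lose a higher power of $B$~\cite{AF} or need $\lambda\sum_xG(x)^2$ to be small~\cite{BFS}.
\end{remark}

Theorem~\ref{thm-U4} also bears on hyperscaling and non-Gaussianity. With $\Lambda_L:=[-L,L]^3\cap\Z^3$ and $M_L:=\sum_{x\in\Lambda_L}\phi_x$, define
\[
\chi_L:=\sum_{x\in\Lambda_L}G(x),\qquad B_L:=\frac1{3\lambda}+\sum_{x\in\Lambda_L}G(x)^2,\qquad g_L:=3-\frac{\langle M_L^4\rangle}{\langle M_L^2\rangle^2}.
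\]
The number $g_L\ge0$ is the renormalized coupling at scale $L$. Hyperscaling predicts that it does not decay like a power of $L$.

\begin{theorem}\label{thm-g}
There are universal $c,c'>0$ such that every critical model \eqref{model} has the following properties.
\begin{enumerate}[(i)]
\item For all integers $L\ge1$, $\ g_L\ge c\,\chi_L^2/(L^3B_L)\ge c'\log(B_{2L}/B_L)$.
\item $\sum_kg_{2^k}=\infty$. In particular, $\limsup_L(\log L)^{1+\delta}g_L=\infty$ for every $\delta>0$.
\item Either $M_L/\langle M_L^2\rangle^{1/2}$ has a non-Gaussian limit in law along a subsequence, or else $G(x)\le|x|^{-3/2+o(1)}$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
By Theorem~\ref{thm-main}, the ratio $G(2Le_1)/G(Le_1)$ cannot tend to $1/2$ at criticality. So no normalization makes the critical two-point function converge to that of the massless free field. By Theorem~\ref{thm-g}(i), if $G(x)$ is comparable to $|x|^{-1-\eta}$ with $\eta<1/2$, then $\inf_Lg_L>0$ and all limits of the normalized block spin are non-Gaussian.
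\end{remark}

Three limitations should be stated. The constant $\eta_0$ comes from a compactness argument and is not explicit. We do not prove that the exponent $\eta$ exists. We also do not exclude the second alternative in Theorem~\ref{thm-g}(iii), which corresponds to the extreme value $\eta=1/2$ left open by~\cite{DCP}. Thus the positivity of the anomalous dimension is unconditional, but non-Gaussianity is not.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec-notation} fixes notation and lists the classical inequalities that we use. Section~\ref{sec-currents} contains the random current argument and proves Theorems~\ref{thm-U4} and~\ref{thm-g}. Section~\ref{sec-rp} contains the reflection positivity argument and proves Theorem~\ref{thm-main} and Corollary~\ref{cor}. Appendix~\ref{sec-appendix} recalls three known auxiliary results.

\subsection{Notations}\label{sec-notation}

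\begin{itemize}
\item We write $a\lesssim b$ if $a\le Cb$ with a constant that does not depend on the model or the scale. Subscripts indicate any further dependence.
\item On $\R^3$, $|\cdot|$ is the supremum norm, $|\cdot|_1$ and $|\cdot|_2$ are the $\ell^1$ and Euclidean norms, and $e_1,e_2,e_3$ is the standard basis.
\item We set $\hat G(p):=\sum_xG(x)e^{ip\cdot x}$ and $E(s):=2-2\cos s$.
\end{itemize}

The following facts about the models \eqref{model} are classical; see for instance~\cite{ADC}.
\begin{itemize}
\item By the Griffiths inequalities, correlation functions are non-negative and increase with the volume, with $\beta$ and with $-r$. So the state $\langle\cdot\rangle$ has all the symmetries of $\Z^3$, and critical correlation functions are limits of subcritical ones. The FKG inequality holds.
\item The Messager--Miracle-Sol\'e inequalities~\cite{MMS} imply
\begin{equation}\label{mms}
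G(x)\ge G(y)\qquad\text{whenever }|y|\ge3|x|.
\end{equation}
\item By the Gaussian inequality~\cite{N}, a $2n$-point function is at most the sum over pairings of products of two-point functions. Moreover~\cite{A},
\begin{equation}\label{U4upper}
0\le-U_4(x,y,z,t)\le2\,G_{xy}G_{zt}.
\end{equation}
Since $U_4$ is symmetric, any of the three pairings may be used on the right.
\item The state is reflection positive with respect to the planes $\{x\cdot e_i=m\}$, $m\in\frac12\Z$, and the diagonal planes $\{x\cdot(e_i-e_j)=0\}$, $i\neq j$.
\item Subcritical models satisfy the infrared bound~\cite{FSS}
\begin{equation}\label{irb}
\hat G(p)\le\big(E(p_1)+E(p_2)+E(p_3)\big)^{-1}.
\end{equation}
\end{itemize}

\section{The random current argument}\label{sec-currents}

By a formula of Aizenman, $|U_4|$ measures the probability that two independent currents, with two sources each, are connected in their sum. The moment method does not apply directly to this event. It applies to a larger one, the intersection of two independent \emph{double} current clusters, because the probability that such a cluster contains a given point is known exactly.

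We bridge this gap in two steps, through the event that the backbone of one current meets an independent double current cluster. Lemma~\ref{lem-cs} shows that $|U_4|$ controls the probability of this event. Lemma~\ref{lem-exchange} shows that the event carries half of the first moment of the number of intersections of the two clusters. Here the backbone plays the role of the loop-erased walk in~\cite{LPS}, and the cluster plays the role of the walk itself.

\subsection{Preliminaries}

Consider an Ising model with spins $\pm1$ and couplings $J_e>0$ on a finite connected graph $(V,\mathcal E)$. In this setting $G_{xy}=\langle\sigma_x\sigma_y\rangle$, and $xy$ denotes the set $\{x\}\triangle\{y\}$. The following material is from~\cite{GHS,A}.

\begin{itemize}
\item A \emph{current} is a map $\n:\mathcal E\to\{0,1,2,\dots\}$. Its weight is $w(\n)=\prod_eJ_e^{\n_e}/\n_e!$, and $\partial\n$ is the set of vertices at which $\n$ has odd degree. If $\cZ$ is the total weight of the currents with $\partial\n=\emptyset$, then those with $\partial\n=xy$ have total weight $\cZ G_{xy}$. Let $\bP^{xy}$ be the corresponding probability measure, and put $\bP^{xy,zt}:=\bP^{xy}\otimes\bP^{zt}$. For a pair $(\n_1,\n_2)$, connections $u\lr v$ and clusters $\cC(u)$ refer to the edges on which $\n_1+\n_2>0$.

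\item \emph{Switching lemma.} Let $\mathcal E'\subset\mathcal E$. Let $F$ be a function of $\n_1+\n_2$ and of the restrictions of $\n_1$ and $\n_2$ to $\mathcal E\setminus\mathcal E'$. Then
\begin{equation}\label{switch}
\sum_{\partial\n_1=X,\ \partial\n_2=Y}w(\n_1)w(\n_2)\,F\,\mathbf 1[u\lr y\text{ using only edges of }\mathcal E']
\end{equation}
is unchanged if $(X,Y)$ is replaced by $(X\triangle uy,\,Y\triangle uy)$. This is the usual lemma on $\mathcal E'$, applied after freezing both currents off $\mathcal E'$. It implies, for every event $H$ that depends only on $\n_1+\n_2$,
\begin{equation}\label{onepoint}
G_{xy}\,\bP^{xy,\emptyset}[u\in\cC(x),\,H]=G_{xu}G_{uy}\,\bP^{xu,uy}[H].
\end{equation}
It also gives Aizenman's formula
\begin{equation}\label{aiz}
-U_4(x,y,z,t)=2\,G_{xy}G_{zt}\,\bP^{xy,zt}[x\lr z].
\end{equation}

\item \emph{Conditioning on a cluster.} If a set $K$ is a cluster, both currents vanish on the edges between $K$ and $K^c$. The weight then factorizes into a part inside $K$ and a part inside $K^c$. We write $\cZ_{K^c}$ for the sourceless partition function of the graph induced on $K^c$.

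\item \emph{The backbone.} Fix an order on $\mathcal E$ and let $\partial\n=xy$. Start at $\gamma_0=x$. If $\gamma_k=y$, stop. Otherwise inspect, in order, the edges at $\gamma_k$ that have not been inspected before, until one with odd $\n_e$ is found, and cross it to reach $\gamma_{k+1}$. Such an edge exists by parity. The resulting path $\gamma(\n)$ is the backbone of $\n$ from $x$ to $y$. We also regard it as a set of vertices.

For a possible initial segment $\alpha=(\gamma_0,\dots,\gamma_k)$, let $\mathcal E(\alpha)$ be the set of edges inspected during these $k$ steps. It depends only on $\alpha$, and each of its edges has an endpoint in $\{\gamma_0,\dots,\gamma_{k-1}\}$. The event that the backbone begins with $\alpha$ is a condition on the parities of $\n$ on $\mathcal E(\alpha)$. This condition is the same for all targets $y\notin\{\gamma_0,\dots,\gamma_{k-1}\}$. Given the whole backbone $\gamma$, the restriction of $\n$ to $\mathcal E\setminus\mathcal E(\gamma)$ has the law of a sourceless current on that edge set.
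\end{itemize}

\subsection{Proof of Theorem \ref{thm-U4}}

Write $(x,y,z,t)=(x_1,x_2,x_3,x_4)$. Let $(\n_1,\n_2,\n_3,\n_4)$ have law $\bP:=\bP^{xy,\emptyset}\otimes\bP^{zt,\emptyset}$. Let $\cC$ be the cluster of $x$ in $\n_1+\n_2$, let $\cC'$ be the cluster of $z$ in $\n_3+\n_4$, and define
\[
\mathcal H:=\{\gamma(\n_1)\cap\cC'\ne\emptyset\}.
\]

\begin{lemma}\label{lem-cs}
We have $G_{xy}G_{zt}\,\bP[\mathcal H]\le|U_4(x,y,z,t)|$.
\end{lemma}

\begin{proof}
Under $\bP^{xy,zt}$, condition on the backbone $\gamma$ of the first current. Primes on $\cZ$ and $G$ will refer to the graph with the edges $\mathcal E(\gamma)$ deleted. Add the second current to the restriction of the first one to this graph, and let $K$ be the cluster of $z$ in the sum. If $x\nlr z$, then $K\cap\gamma=\emptyset$.

For a set $K\ni z,t$ that is disjoint from $\gamma$, no edge inside $K$ has been deleted. Let $W(K)$ be the total weight of the pairs of currents inside $K$, with sources $\emptyset$ and $zt$, whose sum connects $K$. Summing over such sets $K$, we get
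\[
\bP^{xy,zt}[x\nlr z\mid\gamma]\le\frac1{G_{zt}}\sum_KW(K)\,\frac{\cZ'_{K^c}}{\cZ'}\,\frac{\cZ_{K^c}}{\cZ}.
\]
Now use the same decomposition with both currents on the smaller graph, and then with both currents on the full graph. This gives
\[
\sum_KW(K)\Big(\frac{\cZ'_{K^c}}{\cZ'}\Big)^2\le G'_{zt}\le G_{zt},\qquad
\sum_KW(K)\Big(\frac{\cZ_{K^c}}{\cZ}\Big)^2=G_{zt}\,\bP^{zt,\emptyset}[\cC(z)\cap\gamma=\emptyset],
\]
where $G'_{zt}\le G_{zt}$ is the Griffiths inequality. By the Cauchy--Schwarz inequality,
\[
\bP^{xy,zt}[x\nlr z\mid\gamma]\le\bP^{zt,\emptyset}[\cC(z)\cap\gamma=\emptyset]^{1/2}\le1-\tfrac12\,\bP^{zt,\emptyset}[\cC(z)\cap\gamma\neq\emptyset].
\]
Averaging over $\gamma$ yields $\bP^{xy,zt}[x\lr z]\ge\frac12\bP[\mathcal H]$, and \eqref{aiz} finishes the proof.
\end{proof}

For a path $\gamma$ and a set $S$, let $\tau_\gamma(S):=\inf\{k:\gamma_k\in S\}$.

\begin{lemma}\label{lem-exchange}
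Let $S\subset V$ and $u\in V$. Under $\bP^{xu,uy}$, let $\gamma$ be the backbone of $\n_1$ from $x$ to $u$, and let $\gamma^y$ be the backbone of $\n_2$ from $u$ to $y$. Then
\[
G_{xy}\,\bP^{xy,\emptyset}\big[u\in\cC(x),\ \gamma(\n_1)\cap S\ne\emptyset\big]\ \ge\ G_{xu}G_{uy}\,\bP^{xu,uy}\big[\tau_\gamma(S)\le\tau_\gamma(\gamma^y)\big].
\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of possible initial segments $\alpha=(\gamma_0,\dots,\gamma_k)$, $k\ge0$, with $\gamma_0=x$, $\gamma_k\in S$ and $\gamma_0,\dots,\gamma_{k-1}\notin S\cup\{u,y\}$. For $\alpha\in\mathcal A$ define
\[
D_\alpha:=\{\text{the backbone of $\n_1$ begins with $\alpha$}\}\cap\{u\lr y\text{ using no edge of }\mathcal E(\alpha)\}.
\]
The first condition involves only $\n_1$ on $\mathcal E(\alpha)$, and it is the same for the targets $u$ and $y$. So \eqref{switch} with $\mathcal E'=\mathcal E\setminus\mathcal E(\alpha)$ gives
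\begin{equation}\label{Dalpha}
G_{xu}G_{uy}\,\bP^{xu,uy}[D_\alpha]=G_{xy}\,\bP^{xy,\emptyset}[D_\alpha].
\end{equation}

Under $\bP^{xu,uy}$ the time $\tau_\gamma(\gamma^y)$ is finite, because $\gamma$ ends at $u\in\gamma^y$. Suppose that $k:=\tau_\gamma(S)\le\tau_\gamma(\gamma^y)$, and let $\alpha$ consist of the first $k$ steps of $\gamma$. The vertices $\gamma_0,\dots,\gamma_{k-1}$ lie neither in $S$ nor on $\gamma^y$. Hence $\alpha\in\mathcal A$, and $\gamma^y$ joins $u$ to $y$ without using $\mathcal E(\alpha)$. Thus $D_\alpha$ occurs.

Under $\bP^{xy,\emptyset}$ the events $D_\alpha$, $\alpha\in\mathcal A$, are disjoint, since $\alpha$ is the backbone stopped at its first visit to $S$. Each of them implies $\gamma(\n_1)\cap S\neq\emptyset$ and $u\lr y\lr x$. The lemma follows by summing \eqref{Dalpha} over $\mathcal A$.
\end{proof}

We now prove \eqref{U4lower} for the Ising model. Fix $u\in A$ and apply \eqref{onepoint} to $(\n_3,\n_4)$. This replaces $G_{zt}\bP^{zt,\emptyset}$, restricted to $\{u\in\cC'\}$, by $G_{zu}G_{ut}\bP^{zu,ut}$. Under the latter measure, $\cC'$ contains the backbone $\gamma^t$ of $\n_4$ from $u$ to $t$. Lemma~\ref{lem-exchange} with $S=\gamma^t$ gives
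\begin{equation}\label{half}
G_{xy}G_{zt}\,\bP[u\in\cC\cap\cC',\,\mathcal H]\ \ge\ G_{xu}G_{yu}G_{zu}G_{tu}\ \mathbb P\big[\tau_\gamma(\gamma^t)\le\tau_\gamma(\gamma^y)\big].
\end{equation}
Here, under $\mathbb P$, the paths $\gamma,\gamma^y,\gamma^t$ are independent backbones from $x$ to $u$, from $u$ to $y$ and from $u$ to $t$.

Now exchange $y$ and $t$, and denote the new objects by a tilde. We obtain \eqref{half} with the same three paths and the opposite inequality between the two hitting times. The two probabilities add up to at least $1$. With $\mathcal N:=|\cC\cap\cC'\cap A|$, summation over $u$ therefore gives
\begin{equation}\label{first}
T_A\le G_{xy}G_{zt}\,\bE[\mathcal N\mathbf 1_{\mathcal H}]+G_{xt}G_{zy}\,\tilde\bE[\tilde{\mathcal N}\mathbf 1_{\tilde{\mathcal H}}].
\end{equation}
The clusters $\cC$ and $\cC'$ are independent, so Lemma~\ref{lem-two} yields
\[
G_{xy}G_{zt}\,\bE[\mathcal N^2]\le\sum_{u,v\in A}G_{uv}^2\,(G_{xu}G_{yv}+G_{xv}G_{yu})(G_{zu}G_{tv}+G_{zv}G_{tu})\le Q_A.
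\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem-cs}, the first term on the right of \eqref{first} is at most $(Q_A|U_4|)^{1/2}$. The second term obeys the same bound, because $Q_A$ and $U_4$ are symmetric in the four points. Hence $T_A\le2(Q_A|U_4|)^{1/2}$, which is \eqref{U4lower}. Both sides are multiplied by $\beta^2$ when $\sigma$ is replaced by $\sqrt\beta\,\sigma$.

For the $\phi^4$ model we use the Ising approximation of Lemma~\ref{lem-gs}, in which $Na^4=3\lambda$. Choose four distinct Ising spins above $x_1,\dots,x_4$. Apply \eqref{U4lower} to the set of all other Ising spins above $A$. As $N\to\infty$, the three quantities in \eqref{U4lower} are
\[
a^4\,(U_4+o(1)),\qquad Na^8\,(T_A+o(1)),\qquad N^2a^{12}\,(Q_A+o(1)),
\]
where $U_4,T_A,Q_A$ now refer to the $\phi^4$ model. In the last quantity, the pairs of equal Ising spins have relative weight $1/(Na^4)$ and produce the term $\mathbf 1_{u=v}/(3\lambda)$. Dividing by $a^4$ proves \eqref{U4lower}. The inequality involves finitely many correlation functions, so it passes to infinite volume. \qed

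\subsection{Proof of Theorem \ref{thm-g}}

By \eqref{mms}, $G(y)\le\chi_{L/6}/|\Lambda_{L/6}|$ for $|y|>L/2$. This gives
\begin{equation}\label{doubling}
\chi_{2L}\lesssim\chi_{L/2},\qquad B_{2L}-B_L\lesssim L^{-3}\chi_L^2.
\end{equation}
Take $A=\Lambda_{L/2}$ and sum over $x_1,\dots,x_4\in\Lambda_L$. Then $\sum T_A\ge|A|\chi_{L/2}^4$ and $\sum Q_A\le6|A|B_L\chi_{2L}^4$. By Theorem~\ref{thm-U4}, the Cauchy--Schwarz inequality and \eqref{doubling},
\[
g_L\langle M_L^2\rangle^2=\sum|U_4|\ge\frac{(\sum T_A)^2}{4\sum Q_A}\gtrsim\frac{L^3\chi_L^4}{B_L}.
\]
Since $\langle M_L^2\rangle\le|\Lambda_L|\chi_{2L}$, we get $g_L\gtrsim\chi_L^2/(L^3B_L)\gtrsim B_{2L}/B_L-1$. This proves (i), and it follows that
\begin{equation}\label{sumg}
\sum_{k=0}^{n-1}g_{2^k}\gtrsim\log(B_{2^n}/B_1).
\end{equation}
Duminil-Copin and Panis~\cite{DCP} proved that $\sum_xG(x)^2=\infty$ for the critical Ising and $\phi^4$ models on $\Z^3$. This gives (ii).

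For (iii), the Gaussian inequality bounds all moments of $M_L/\langle M_L^2\rangle^{1/2}$ uniformly in $L$. If $\limsup_kg_{2^k}>0$, some subsequential limit therefore has variance $1$ and fourth moment less than $3$. If $g_{2^k}\to0$, then \eqref{sumg} gives $B_L=L^{o(1)}$, and $|x|^3G(x)^2\lesssim B_{|x|}$ by \eqref{mms}. \qed

\section{The reflection positivity argument}\label{sec-rp}

We measure the saturation of the infrared bound by a monotone function $Z$ of the scale. The goal is to show that $Z$ loses a fixed factor at a positive fraction of the scales.

Suppose that $Z$ is almost constant over many scales. We first show that the rescaled two-point function is then close to the Newtonian kernel. Next we place three arguments of $U_4$ on a coordinate axis and regard $U_4$ as a function of the fourth. This function is bounded, it tends to zero at infinity, and reflection positivity makes it harmonic off the axis in the limit. A line has zero capacity in $\R^3$, so the limit vanishes. This contradicts Theorem~\ref{thm-U4}.

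\subsection{Preliminaries}

It is enough to prove Theorem~\ref{thm-main} for subcritical models, and we consider only these from now on. Define
\[
Z(s):=E(s)\,\hat G(se_1),\qquad 0<s\le\pi.
\]
By \eqref{irb} and Lemma~\ref{lem-spectral}, $Z$ is non-decreasing and $0<Z\le1$. By the same lemma, $\hat G(p)$ is non-increasing in each $|p_j|\in[0,\pi]$.

\begin{lemma}\label{lem-apriori}
For $L\ge1$, $|p|\le\pi L$ and $x\neq0$,
\[
\hat G(p/L)\lesssim Z(1/L)L^2\,(1+|p|^{-2}),\qquad\chi_L\lesssim Z(1/L)L^2,\qquad G(x)\lesssim\frac{Z(1/|x|)}{|x|}.
\]
\end{lemma}

\begin{proof}
With $s=|p|$ we have $\hat G(p/L)\le\hat G(se_1/L)$. This is at most $Z(1/L)/E(1/L)$ if $s\ge1$, and at most $Z(1/L)/E(s/L)$ if $s\le1$. The first bound follows.

For $f\in C_c^\infty(\R^3)$, let $\hat f_L(p):=L^{-3}\sum_xf(x/L)e^{-ip\cdot x/L}$. Summation by parts gives $|\hat f_L(p)|\lesssim_f(1+|p|)^{-4}$ for $|p|\le\pi L$. By Parseval's identity,
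\begin{equation}\label{parseval}
\sum_xG(x)f(x/L)=\int_{|p|\le\pi L}\hat G(p/L)\,\hat f_L(p)\,\frac{\dd p}{(2\pi)^3}.
\end{equation}
Taking $f\ge0$ with $f=1$ on $[-1,1]^3$ gives the second bound. The third follows because $G(x)\lesssim|x|^{-3}\chi_{|x|}$ by \eqref{mms}.
\end{proof}

Let $\ell$ be the smallest power of $2$ with $\ell\ge\max(1,1/\lambda)$. Put $L_k:=2^k\ell$ and
\[
z_0:=1,\qquad z_k:=Z(1/L_k)\quad\text{for }k\ge1.
\]
The sequence $(z_k)$ is non-increasing. We call $k\ge1$ \emph{good} if
\[
z_j\le2^{(k-j)/4}z_k\qquad\text{for all }0\le j\le k.
\]
By Lemma~\ref{lem-apriori}, $B_\ell\lesssim\ell$, and the shell $L_j<|x|\le L_{j+1}$ contributes $O(L_jz_j^2)$ to the bubble diagram. Hence
\begin{equation}\label{bubble}
B_{L_k}\lesssim\sum_{j=0}^kL_jz_j^2\lesssim L_kz_k^2\qquad\text{if $k$ is good}.
\end{equation}

\subsection{Proof of Theorem \ref{thm-main}}

\begin{proposition}\label{prop-drop}
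There is an integer $K\ge2$ such that, for every subcritical model and every good $k>K$,
\[
z_{k+K}\le(1-1/K)\,z_{k-K}.
\]
\end{proposition}

\begin{proof}
Suppose not. Then for every $n\ge2$ there are a subcritical model and a good $k>n$ with $z_{k+n}>(1-1/n)z_{k-n}$. Write $L=L_k$ and $z=z_k$, and leave the dependence on $n$ implicit. Since $k$ is good, $z\ge2^{-k/4}\ge L^{-1/4}$. So, as $n\to\infty$,
\begin{equation}\label{flat}
L\to\infty,\qquad zL^2\to\infty,\qquad Z(s/L)/z\to1\quad\text{for every fixed }s>0.
\end{equation}

\smallskip
\emph{Step 1: the two-point function becomes Newtonian.} Let $F_n(p):=zL^2/\hat G(p/L)$. We claim that $F_n(p)\to|p|_2^2$ for every $p\in\R^3$. It suffices to identify the pointwise limit $F:\R^3\to[0,\infty]$ along an arbitrary free ultrafilter. The function $F$ has the symmetries of the cube, and $F(se_1)=s^2$ by \eqref{flat}.

Let $v=e_1$ or $v=e_1-e_2$, and let $q\perp v$. We apply Lemma~\ref{lem-spectral} and pass to the limit. For the diagonal direction, the extra term $\hat G(p/L+\pi(e_1+e_2))$ is bounded by \eqref{irb}, so it is negligible compared with $zL^2$. We find that $s\mapsto F(q+sv)$ is non-decreasing for $s\ge0$.

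For $p_1\ge p_2\ge p_3\ge0$, consider the moves
\begin{equation}\label{moves}
(p_1,p_2,p_3)\ \longrightarrow\ (p_1+p_2,0,p_3)\ \longrightarrow\ (p_1+p_2+p_3,0,0).
\end{equation}
They increase $s$ along the directions $e_1-e_2$ and $e_1-e_3$. Together with monotonicity along the axes, this gives $|p|^2\le F(p)\le|p|_1^2$. In particular $F$ is finite. The concavity in Lemma~\ref{lem-spectral} now passes to the limit as well, and shows that
\[
\psi(\tau):=F(q+\sqrt\tau\,v)\quad\text{is concave on }[0,\infty).
\]

If a concave function satisfies $\psi(\tau)\ge\kappa\tau$ for all $\tau\ge0$, then $\psi(\tau)-\kappa\tau$ is non-decreasing. For $v=e_1$ this applies with $\kappa=1$, because $F(p)\ge|p|^2$. Using it in each of the three coordinates gives
\[
D(p):=F(p)-|p|_2^2\ge0.
\]
Consequently it applies for $v=e_1-e_2$ with $\kappa=2$. So $D$ does not decrease under the moves \eqref{moves}, and $D(p)\le D(|p|_1e_1)=0$. This proves the claim.

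By \eqref{parseval}, Lemma~\ref{lem-apriori} and dominated convergence,
\begin{equation}\label{newton}
\frac1{zL^2}\sum_xG(x)f(x/L)\longrightarrow\int_{\R^3}\frac{f(\xi)}{4\pi|\xi|_2}\,\dd\xi\qquad\text{for all }f\in C_c^\infty(\R^3).
\end{equation}
Take $f\ge0$ non-zero and supported in $\{18\le|\xi|\le19\}$, and use \eqref{mms}. For large $n$ this gives the first of the two bounds
\begin{equation}\label{twosided}
G(x)\gtrsim z/L\quad\text{for }|x|\le6L,\qquad\qquad G(x)\lesssim z/|x|\quad\text{for }|x|\ge L.
\end{equation}
The second one is contained in Lemma~\ref{lem-apriori}.

\smallskip
\emph{Step 2: the rescaled four-point function.} Let $y_1=-Le_1$, $y_2=0$ and $y_3=Le_1$. Define
\[
u_n(\xi):=-(L/z)^2\,U_4(\lfloor L\xi\rfloor,y_1,y_2,y_3),\qquad\xi\in\R^3.
\]
Every site $x$ is at distance at least $\max(L,|x|)$ from $y_1$ or from $y_3$. Pair $x$ with that point in \eqref{U4upper} and use \eqref{twosided}. This gives
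\begin{equation}\label{ubound}
0\le u_n(\xi)\lesssim(1+|\xi|)^{-1}.
\end{equation}
Along a subsequence, $u_n$ converges weakly-$*$ in $L^\infty(\R^3)$ to a function $u$ that also satisfies \eqref{ubound}.

Let $x\in4Le_2+\Lambda_L$, and apply Theorem~\ref{thm-U4} to $x,y_1,y_2,y_3$ with $A=4Le_3+\Lambda_{L/2}$. All distances between these four points and the points of $A$ lie in $[2L,6L]$. By \eqref{twosided} and \eqref{bubble},
\[
T_A\gtrsim L^3(z/L)^4,\qquad Q_A\lesssim L^3(z/L)^4B_L\lesssim L^3(z/L)^4\,Lz^2.
\]
Therefore $|U_4(x,y_1,y_2,y_3)|\gtrsim(z/L)^2$, and
\begin{equation}\label{unonzero}
u\ge c>0\qquad\text{almost everywhere on }4e_2+[-1,1]^3.
\end{equation}

\smallskip
\emph{Step 3: $u$ is harmonic off the axis $\R e_1$.} Let $f\in C_c^\infty(\R^3)$ be supported in $\{\xi_2\ge\delta\}$ for some $\delta\in(0,1)$. Set
\[
\Phi:=(L/z)^{1/2}L^{-3}\sum_x(\Delta f)(x/L)\,\phi_x,\qquad Y:=(L/z)^{3/2}\,\phi_{y_1}\phi_{y_2}\phi_{y_3}.
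\]
Let $\theta$ be the reflection in the plane $\{x\cdot e_2=\lfloor\delta L/2\rfloor\}$. The variables $\Phi$ and $Y$ depend on spins on opposite sides of this plane. By reflection positivity,
\[
\langle\Phi Y\rangle^2\le\langle\Phi\,\theta\Phi\rangle\,\langle Y\,\theta Y\rangle.
\]
For large $n$, the six points appearing in $Y\,\theta Y$ are at mutual distances at least $\delta L/2$. So $\langle Y\,\theta Y\rangle\lesssim_\delta1$ by the Gaussian inequality, Lemma~\ref{lem-apriori} and \eqref{flat}.

Let $f^\theta$ be the mirror image of $f$ in the plane $\{\xi_2=\delta/2\}$. We can write
\[
\langle\Phi\,\theta\Phi\rangle=\frac1{zL^2}\sum_wG(w)\,h_n(w/L),
\]
where the Riemann sums $h_n$ are supported in a fixed compact set and converge uniformly to $h(\zeta)=\int\Delta f(\xi)\,\Delta f^\theta(\xi+\zeta)\,\dd\xi$. By \eqref{newton} and the bound on $\chi_L$ in Lemma~\ref{lem-apriori},
\[
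\langle\Phi\,\theta\Phi\rangle\longrightarrow\iint\frac{\Delta f(\xi)\,\Delta f^\theta(\xi')}{4\pi|\xi-\xi'|_2}\,\dd\xi\,\dd\xi'=-\int f\,\Delta f^\theta=0,
\]
because $f$ and $f^\theta$ have disjoint supports. Hence $\langle\Phi Y\rangle\to0$.

The three Wick terms in $U_4$ also vanish in the limit. Indeed, $(L/z)^{1/2}\langle\Phi\,\phi_{y_j}\rangle\to-f(y_j/L)=0$ by \eqref{newton}, while $(L/z)G(y_i-y_{i'})$ is bounded for $i\neq i'$. We conclude that $\int u\,\Delta f=0$.

The same argument applies in each of the four half-spaces $\{\pm\xi_2>0\}$ and $\{\pm\xi_3>0\}$, which cover $\R^3\setminus\R e_1$. By Weyl's lemma, $u$ agrees almost everywhere with a harmonic function on this set.

\smallskip
\emph{Step 4: contradiction.} Let $d(\xi)$ be the Euclidean distance from $\xi$ to the axis, so that $\log d$ is harmonic off the axis. For $\kappa,R>0$, the function $u-\kappa\log(R/d)$ is harmonic on $\{|\xi|_2<R\}\setminus\R e_1$. It tends to $-\infty$ at the axis, and it is at most $C/R$ on the sphere by \eqref{ubound}. The maximum principle bounds it by $C/R$ inside. Letting $\kappa\to0$ and then $R\to\infty$ gives $u=0$, which contradicts \eqref{unonzero}.
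\end{proof}

It remains to count scales. Fix $m\ge1$ and let $H:=\log_2(1/z_m)$. The sequence $w_k:=\log_2z_k+k/4$ starts at $0$ and has increments at most $1/4$. An index $k$ is good exactly when $w_k=\max_{j\le k}w_j$. So the running maximum of $w$ increases only at good indices, and by at most $1/4$ each time. Hence at least $4w_m=m-4H$ indices in $[1,m]$ are good.

By Proposition~\ref{prop-drop} and telescoping,
\[
\frac{m-4H-2K}{K}\le\sum_{K<k\le m-K}\log_2\frac{z_{k-K}}{z_{k+K}}\le2KH.
\]
With $\eta_0:=1/(2K^2+4)$, this says that $H\ge\eta_0(m-2K)$, that is, $z_m\lesssim2^{-\eta_0m}$.

For $L_m\le|x|<L_{m+1}$, Lemma~\ref{lem-apriori} now gives
\[
G(x)\lesssim z_m/|x|\lesssim|x|^{-1}(|x|/\ell)^{-\eta_0}.
\]
For $|x|<L_1$ it gives $G(x)\lesssim|x|^{-1}$. Since $\ell\le2/\min(1,\lambda)$, we obtain \eqref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $\bar\lambda\varepsilon\le1$ and $x\ne y$, Theorem~\ref{thm-main} reads
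\[
\langle\varphi_\varepsilon(x)\varphi_\varepsilon(y)\rangle\le C|x-y|^{-1}(1+\bar\lambda|x-y|)^{-\eta_0}.
\]
Let $f_i=f(\cdot-x_i)$. The variables $\varphi_\varepsilon(|f_i|)\pm F_i(\varphi_\varepsilon(f_i))$ are non-decreasing functions of the field. So the FKG inequality gives
\[
\big|\mathrm{Cov}\big(F_1(\varphi_\varepsilon(f_1)),F_2(\varphi_\varepsilon(f_2))\big)\big|\le\langle\varphi_\varepsilon(|f_1|)\,\varphi_\varepsilon(|f_2|)\rangle.
\]
The supports of $f_1$ and $f_2$ are at distance at least $|x_1-x_2|/2$. Letting $\varepsilon\to0$ proves the claim.
\end{proof}

\appendix
\section{Auxiliary results}\label{sec-appendix}

The first result is from the appendix of~\cite{ADC}. We include its short proof.

\begin{lemma}\label{lem-two}
For an Ising model on a finite connected graph,
\[
G_{xy}\,\bP^{xy,\emptyset}[u,v\in\cC(x)]\le G_{uv}\,(G_{xu}G_{yv}+G_{xv}G_{yu}).
\]
\end{lemma}

\begin{proof}
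By \eqref{onepoint}, the left side equals $G_{xu}G_{uy}\bP^{xu,uy}[v\lr u]$. Let $G^*$ be the two-point function of the graph induced on $\cC(v)^c$, set to zero if one of its arguments lies in $\cC(v)$. By the Griffiths inequality, $X:=G^*_{xu}/G_{xu}$ and $Y:=G^*_{uy}/G_{uy}$ lie in $[0,1]$. Conditioning on $\cC(v)$ gives
\[
\bP^{xu,uy}[v\nlr u]=\bE^{\emptyset,\emptyset}[XY],\qquad\bP^{xu,\emptyset}[v\nlr u]=\bE^{\emptyset,\emptyset}[X],\qquad\bP^{uy,\emptyset}[v\nlr u]=\bE^{\emptyset,\emptyset}[Y].
\]
Since $1-XY\le(1-X)+(1-Y)$, another use of \eqref{onepoint} yields
\[
\bP^{xu,uy}[v\lr u]\le\frac{G_{xv}G_{vu}}{G_{xu}}+\frac{G_{uv}G_{vy}}{G_{uy}}.\qedhere
\]
\end{proof}

The next result is the approximation of Simon and Griffiths~\cite{SG}, in our normalization.

\begin{lemma}\label{lem-gs}
Consider a ferromagnetic $\phi^4$ model on a finite graph, with quartic coupling $\lambda$, and let $a:=(3\lambda/N)^{1/4}$. For all large $N$ there is a ferromagnetic Ising model with $N$ spins above each site and the following property. For distinct spins $i_1,\dots,i_k$ lying above sites $x_1,\dots,x_k$, with $k\le4$,
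\[
a^{-k}\langle\sigma_{i_1}\cdots\sigma_{i_k}\rangle\longrightarrow\langle\phi_{x_1}\cdots\phi_{x_k}\rangle\qquad\text{as }N\to\infty,
\]
uniformly in the choice of the spins.
\end{lemma}

\begin{proof}
Let $s_x$ be the average of the $N$ spins above $x$. Give the spins the weight $\exp(\frac N2\sum_xs_x^2)$ times the quadratic part of the $\phi^4$ weight evaluated at $\phi=s/a$. This is ferromagnetic for large $N$. By~\cite{SG}, $s/a$ converges in law and in all moments to the $\phi^4$ model; note that $Ns^4/12=\lambda\phi^4/4$. The spins above a site are exchangeable. In the expansion of a moment of $s/a$, the terms with a repeated spin carry a factor $1/(Na^2)$, which tends to $0$.
\end{proof}

Finally we recall the spectral representation along an axis and along a diagonal; compare Section~5 of~\cite{ADC}.

\begin{lemma}\label{lem-spectral}
In a subcritical model \eqref{model}, $\hat G>0$ and the following statements hold.
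\begin{enumerate}[(i)]
\item For $q\perp e_1$, $\ 1/\hat G(q+se_1)$ is a non-decreasing concave function of $E(s)$. Moreover, $E(s)\hat G(q+se_1)$ is a non-decreasing function of $E(s)$.
\item For $q\perp e_1-e_2$ and $p=q+s(e_1-e_2)$, $\ 1/\big(\hat G(p)+\hat G(p+\pi(e_1+e_2))\big)$ is a non-decreasing concave function of $E(2s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the spins on one sublattice, the other spins are independent and non-degenerate. Hence $\hat G>0$.

Let $v=e_1$ or $v=e_1-e_2$, and put
\[
b_n:=\sum_{x:\ x\cdot v=n|v|_2^2}G(x)e^{iq\cdot x}.
\]
This sequence is real, even and summable. Apply reflection positivity to linear combinations of the sums of $e^{iq\cdot x}\phi_x$ over layers, truncated to a large box. For $v=e_1$ use planes through sites and planes between sites. For $v=e_1-e_2$ use the diagonal plane, first with the even layers and then with the odd layers. This shows that the matrices $(b_{m+n})_{m,n\ge0}$ and $(b_{m+n+1})_{m,n\ge0}$ are positive semidefinite.

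Therefore $b_n=\int t^{|n|}\mu(\dd t)$ for a positive measure $\mu$ on $[0,1)$, and
\[
\sum_nb_ne^{in\omega}=\int\frac{1-t^2}{(1-t)^2+tE(\omega)}\,\mu(\dd t).
\]
For $v=e_1$ and $\omega=s$, the left side is $\hat G(q+se_1)$. For $v=e_1-e_2$ and $\omega=2s$, it is $\frac12\big(\hat G(p)+\hat G(p+\pi(e_1+e_2))\big)$. The product of the right side with $E(\omega)$ is non-decreasing in $E(\omega)$. Its reciprocal equals
\[
\inf\Big\{\int\psi(t)^2\,\frac{(1-t)^2+tE(\omega)}{1-t^2}\,\mu(\dd t)\ :\ \int\psi\,\dd\mu=1\Big\},
\]
which is an infimum of non-decreasing affine functions of $E(\omega)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II, \emph{Comm. Math. Phys.} 86 (1982).

\bibitem{ABF} M. Aizenman, D. Barsky, R. Fern\'andez, The phase transition in a general class of Ising-type models is sharp, \emph{J. Stat. Phys.} 47 (1987).

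\bibitem{ADC} M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, \emph{Ann. of Math.} 194 (2021).

\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{AF} M. Aizenman, R. Fern\'andez, On the critical behavior of the magnetization in high-dimensional Ising models, \emph{J. Stat. Phys.} 44 (1986).

\bibitem{BD} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{BDW} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, preprint (2025).

\bibitem{BFS} D. Brydges, J. Fr\"ohlich, A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, \emph{Comm. Math. Phys.} 91 (1983).

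\bibitem{BMS} D. Brydges, P. K. Mitter, B. Scoppola, Critical $(\Phi^4)_{3,\epsilon}$, \emph{Comm. Math. Phys.} 240 (2003).

\bibitem{DG} P. Duch, M. Gubinelli, Mass gap for the fractional $\Phi^4_2$ model, arXiv:2611.17119.

\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.

\bibitem{DCP} H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{FO} J. Feldman, K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled $(\varphi^4)_3$ quantum field theories, \emph{Ann. Physics} 97 (1976).

\bibitem{F} J. Fr\"ohlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions, \emph{Nuclear Phys. B} 200 (1982).

\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).

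\bibitem{GHS} R. Griffiths, C. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} 11 (1970).

\bibitem{GH} M. Gubinelli, M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021).

\bibitem{GHR} M. Gubinelli, M. Hofmanov\'a, N. Rana, Decay of correlations in stochastic quantization: the exponential Euclidean field in two dimensions, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} (2025).

\bibitem{KPSV} F. Kos, D. Poland, D. Simmons-Duffin, A. Vichi, Precision islands in the Ising and $O(N)$ models, \emph{J. High Energy Phys.} 08 (2016), 036.

\bibitem{LPS} R. Lyons, Y. Peres, O. Schramm, Markov chain intersections and the loop-erased walk, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

\bibitem{MR} O. McBryan, J. Rosen, Existence of the critical point in $\phi^4$ field theory, \emph{Comm. Math. Phys.} 51 (1976).

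\bibitem{MMS} A. Messager, S. Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet, \emph{J. Stat. Phys.} 17 (1977).

\bibitem{N} C. M. Newman, Gaussian correlation inequalities for ferromagnets, \emph{Z. Wahrsch. Verw. Gebiete} 33 (1975).

\bibitem{P} K. Pohlmeyer, The Jost--Schroer theorem for zero-mass fields, \emph{Comm. Math. Phys.} 12 (1969).

\bibitem{OA} Polynomial one-arm decay for the critical Ising model in dimension three, arXiv:2612.12311.

\bibitem{SG} B. Simon, R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, \emph{Comm. Math. Phys.} 33 (1973).

\bibitem{Sl} G. Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, \emph{Comm. Math. Phys.} 358 (2018).

\bibitem{WF} K. Wilson, M. Fisher, Critical exponents in 3.99 dimensions, \emph{Phys. Rev. Lett.} 28 (1972).

\end{thebibliography}

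\end{document}
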